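\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Quartic Thue equations have at most twelve solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an irreducible binary quartic form with integer coefficients. We show that $|F(x,y)|=1$ has at most $12$ solutions up to sign, and at most $8$ unless $F$ splits over $\mathbb{R}$. Nothing is assumed about the discriminant; the previous bound in this generality was $276$. The proof applies the hypergeometric method to the four cubic factors of $F$ at once and combines it with an arithmetic gap principle.
\end{abstract}

\maketitle

\section{Introduction}

Let
$$
F(x,y)=a_0x^4+a_1x^3y+a_2x^2y^2+a_3xy^3+a_4y^4
$$
be an irreducible form with integer coefficients and discriminant $D$. We are concerned with the number $N_F$ of integer solutions of
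\begin{equation}\label{thue}
|F(x,y)|=1,
\end{equation}
where $(x,y)$ and $(-x,-y)$ are identified. The signature of $F$ records the number of real roots of $F(t,1)$ and the number of pairs of non-real roots. Improving on her work with Okazaki \cite{AO}, Akhtari \cite{Akh} proved that $N_F\le 6$, $14$, $26$ in signatures $(0,2)$, $(2,1)$, $(4,0)$, provided that $|D|$ is sufficiently large. Our main result has smaller constants and no such hypothesis.

\begin{thm}\label{main}
For every irreducible binary quartic form $F$ with integer coefficients and a real root, equation \eqref{thue} has at most $U_F$ solutions, where $U_F$ is as follows.

\medskip
\begin{center}
\begin{tabular}{l@{\qquad}l}
\hline
Signature of $F$ & $U_F$\\
\hline
$(2,1)$ & $8$\\
$(4,0)$ & $12$\\
\hline
\end{tabular}
\end{center}
\end{thm}

The best earlier bound valid for all discriminants is $N_F\le276$, proved by Akhtari in the appendix to \cite{Bha} with the help of computations of Bennett and Rechnitzer. That appendix also records the conjecture that $N_F\le 8$ for every $F$. In signature $(0,2)$, G.~V.~Chudnovsky \cite[Theorem 2(a)]{GC}, completing work of Nagell \cite{Nag}, showed that $N_F\le4$ for every discriminant. Together with Theorem \ref{main} this gives the following.

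\begin{cor}
If $F(t,1)$ has $r$ real roots, then $N_F\le 2r+4$. In particular, the conjecture $N_F\le8$ holds for every irreducible quartic form that does not split over $\mathbb{R}$.
\end{cor}

More is known when the discriminant is very large. Okazaki \cite{Oka} announced the bound $12$ in signature $(4,0)$ for sufficiently large $D$. Using a recent spectral height inequality, D.~V.~and G.~V.~Chudnovsky \cite{CC} obtain $N_F\le6$ in signature $(4,0)$ for $\log D\ge21000$, and $N_F\le4$ in signature $(2,1)$ for $\log|D|\ge3500$. Neither of these two bounds extends to all discriminants. The totally real form $x^4-4x^3y-x^2y^2+4xy^3+y^4$ represents $1$ eight times \cite{MPR}. The form $x^4+5x^3y-6x^2y^2+y^4$, of signature $(2,1)$, takes the value $1$ at $(1,0)$, $(0,1)$, $(1,1)$, $(-6,1)$ and $(2,3)$.

We do not prove the conjecture in signature $(4,0)$, and we do not claim that the bounds of Theorem \ref{main} are attained. Our argument sets aside two solutions for each real root, which in that signature already accounts for eight.

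The approximations in Section \ref{large} are those of Thue and Siegel for cubic irrationalities, written as integrals. Evertse \cite{Ev1} and Bennett \cite{Ben} used them to count solutions of cubic equations, and their use on cubic factors over number fields goes back to Evertse \cite{Ev2}. Removing common factors from the coefficients is an idea of Chudnovsky \cite{Chu}. In degree four we gain from the fact that an approximation can vanish only together with its conjugates, which turns out to be impossible. The second ingredient is a pair of congruences modulo the square of the determinant of two solutions. We use neither linear forms in logarithms nor the $abc$ inequality, and the numerical steps can be checked by hand.

\section{Preliminaries}\label{pre}

Let $P$ be a solution of \eqref{thue}. After a substitution in $GL_2(\mathbb{Z})$ and a change of sign, $P=(1,0)$ and $f(t)=F(t,1)$ is monic. We then say that we work \emph{at $P$}. The polynomial $f$ is determined up to the substitutions $t\mapsto\pm t+k$ with $k\in\mathbb{Z}$. The other solutions correspond to the reduced fractions $\rho=x/y$ with $y\ge1$ and $|f(\rho)|=y^{-4}$. Roots that correspond under a substitution are denoted by the same letter.

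Let $\alpha_1,\dots,\alpha_4$ be the roots of $f$, let $Q=(x,y)$ be another solution, and put $u_i=x-\alpha_iy$. Then $u_1u_2u_3u_4=\pm1$, and passing from $P$ to $Q$ has the effect
\begin{equation}\label{move}
\alpha_i-\alpha_j\ \longmapsto\ \pm\frac{\alpha_i-\alpha_j}{u_iu_j}.
\end{equation}
Hence the absolute values of the three numbers
\begin{equation}\label{three}
(\alpha_1-\alpha_2)(\alpha_3-\alpha_4),\quad(\alpha_1-\alpha_3)(\alpha_4-\alpha_2),\quad(\alpha_1-\alpha_4)(\alpha_2-\alpha_3)
\end{equation}
do not depend on $P$. We call them $M_1\le M_2\le M_3=M$. The numbers \eqref{three} have sum zero, so $M_2\ge M/2$. Half the sum of their squares is the integer $I=a_2^2-3a_1a_3+12a_0a_4$, and $M_1M_2M_3=\sqrt{|D|}$.

The smallest absolute discriminant of a cubic field is $23$. For quartic fields of signatures $(2,1)$ and $(4,0)$ it is $275$ and $725$ respectively (see \cite{PZ}). Therefore
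\begin{equation}\label{disc}
|D|\ge275\ \text{ in signature }(2,1),\qquad D\ge725\ \text{ in signature }(4,0).
\end{equation}

Fix a real root $\alpha$ of $f$ and call the others $\beta_1,\beta_2,\beta_3$. Put $X_j=|\alpha-\beta_j|$, and let $g_j$ be the distance between the two roots other than $\alpha$ and $\beta_j$. We number the roots so that $X_jg_j=M_j$, and write
$$
X=X_\alpha(P)=|f'(\alpha)|^{1/3},\qquad g=\max_j g_j,\qquad \delta=M/X^2 .
$$
By \eqref{move},
\begin{equation}\label{XQ}
X_\alpha(Q)=X\,|x-\alpha y|^{-2/3},
\end{equation}
so distinct solutions have distinct values of $X_\alpha$.

\begin{lemma}\label{cluster}
We have $|X/X_j-1|\le\delta$ for each $j$, and $g\le(1+\delta)M/X$.
\end{lemma}
\begin{proof}
The numbers $X^3/X_j$ have geometric mean $X^2$. They differ pairwise by at most $M$, since for instance $|X_1X_2-X_1X_3|\le X_1g_1$. The second claim follows from $g_j=M_j/X_j$.
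\end{proof}

Direct expansion shows that
\begin{equation}\label{ident}
\sum_{i<j}\left(|w_i|^2-|w_j|^2\right)^2=18|AB|^2\quad\text{if } w_j=A+Be^{2\pi\sqrt{-1}\,j/3}\quad(j=1,2,3).
\end{equation}
A triple with sum zero has the form $m_j=e^{2\pi\sqrt{-1}\,j/3}w_j$, and then $\sum m_j^2=6AB$. Thus
\begin{equation}\label{ident2}
\Bigl|\tfrac12\sum m_j^2\Bigr|^2=\tfrac12\sum_{i<j}\left(|m_i|^2-|m_j|^2\right)^2\quad\text{if } m_1+m_2+m_3=0.
\end{equation}

For a cubic $t^3+at^2+bt+c$ with discriminant $\Delta$ we put $h=a^2-3b$ and $T=2a^3-9ab+27c$. These are invariant under translation, and $27\Delta=4h^3-T^2$. If the set of roots has diameter $g$, then \eqref{ident2}, applied to the differences of the roots, gives $|h|\le g^2$.

\section{Summary of the Proof}\label{summary}

The first step shows that each real root has at most one large solution.

\begin{prop}\label{P1}
Put $K=109$ in signature $(4,0)$ and $K=159$ in signature $(2,1)$. For each real root $\alpha$, at most one solution $P$ of \eqref{thue} satisfies
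$$
X_\alpha(P)^2\ge KM_2M^6 .
$$
\end{prop}

By Thue's theorem there are finitely many solutions, so the following definition makes sense.

\medskip
\noindent\textbf{Definition.} For each real root $\alpha$, discard the two solutions with the largest values of $X_\alpha$ (or all solutions, if there are fewer than two). Let $\mathfrak{T}$ be the set of solutions that are not discarded for any root.

\begin{prop}\label{P2}
In signatures $(4,0)$ and $(2,1)$ we have $|\mathfrak{T}|\le4$.
\end{prop}

Theorem \ref{main} follows at once from Proposition \ref{P2}. To prove it, we take $P\in\mathfrak{T}$ and the solution $Q$ with the second largest value of $X_\alpha$. Proposition \ref{P1} bounds the determinant of $P$ and $Q$ from above, and Sections \ref{gap} and \ref{farey} bound it from below. In Sections \ref{real} and \ref{mixed} we show that these bounds conflict for at least one of any five elements of $\mathfrak{T}$.

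\section{Large solutions; the Proof of Proposition \ref{P1}}\label{large}

Let $C=(t-e_1)(t-e_2)(t-e_3)$, and let $\Psi_k$ be a primitive of $C^k$. Using brackets for divided differences, put
$$
U_k=\Psi_k[e_1,e_2,e_3],\qquad V_k=\Psi_k[e_2,e_3],\qquad \Theta_k=(x-e_1y)U_k-yV_k .
$$
Thus $V_k$ is the mean of $C^k$ on the segment from $e_2$ to $e_3$. By Leibniz's rule, $\Theta_k$ is the second divided difference of $(x-ty)\Psi_k(t)$, so it is symmetric in $e_1,e_2,e_3$. With $n=3k+1$, put
$$
N_k=\frac{n!\,\lfloor n/4\rfloor!}{\lfloor n/2\rfloor!\,\lfloor n/3\rfloor!^2\,\lfloor n/12\rfloor!},\qquad
b_k=\frac{(2k)!\,k!}{(3k+1)!},\qquad c_k=\frac{k!^2}{(2k+1)!}.
$$

\begin{lemma}\label{denom}
We have $N_k\Theta_k\in\mathbb{Z}[e_1,e_2,e_3,x,y]$.
\end{lemma}
\begin{proof}
It suffices to show that $N_kV_k$ has integer coefficients, because
\begin{equation}\label{UV}
(e_1-e_3)U_k=\Psi_k[e_1,e_2]-\Psi_k[e_2,e_3].
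\end{equation}
Euler's beta integral gives
$$
V_k=(-1)^k(e_2-e_3)^{2k}\sum_{i+j=k}\frac{k!\,(k+i)!\,(k+j)!}{i!\,j!\,(3k+1)!}(e_2-e_1)^i(e_3-e_1)^j .
$$
Let $m$ be a prime power, and let $k_0,i_0,j_0$ be the least non-negative residues of $k,i,j$ modulo $m$. In Legendre's formula for the valuation of the coefficient above, $m$ contributes
$$
\Bigl\lfloor\frac{k_0+i_0}{m}\Bigr\rfloor+\Bigl\lfloor\frac{k_0+j_0}{m}\Bigr\rfloor-\Bigl\lfloor\frac{3k_0+1}{m}\Bigr\rfloor .
$$
The last floor is the residue of $\lfloor n/m\rfloor$ modulo $3$. If it equals $2$, then $(k_0+i_0)+(k_0+j_0)\ge3k_0\ge2m-1$, so one of the other floors equals $1$. Hence the contribution is at least $-1$, and it is non-negative when $3$ divides $\lfloor n/m\rfloor$.

The contribution of $m$ to $N_k$ is $\varphi(\lfloor n/m\rfloor)$, where
$$
\varphi(\nu)=\nu-\lfloor\nu/2\rfloor-2\lfloor\nu/3\rfloor+\lfloor\nu/4\rfloor-\lfloor\nu/12\rfloor .
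$$
This function has period $12$, with values $0,1,1,0,1,2,0,1,2,1,1,2$ at $\nu=0,\dots,11$. It is non-negative, and positive when $3\nmid\nu$.
\end{proof}

\begin{lemma}\label{growth}
For $k\ge1$ we have $2N_k^4b_kc_k^2\le729^k/4$.
\end{lemma}
\begin{proof}
The first four values of $N_k$ are $12$, $210$, $1680$, $90090$. For $k=1,2,3$ the left side equals $96$, $41160$, $967680$. Let $\theta^4=4\cdot3^9$. Since $\varphi(n)=1$, summation by parts gives
$$
\frac{N_{k+4}}{\theta^4N_k}=\prod_{\nu=n+1}^{n+12}\nu^{\varphi(\nu)-\varphi(\nu-1)}=\prod_{\nu=n+1}^{n+12}\Bigl(1+\frac1\nu\Bigr)^{1-\varphi(\nu)} .
$$
The partial sums of $1-\varphi(\nu)$ starting at $\nu=n+1$ never exceed $1$. Hence $N_{k+4j}\le(1+\frac1{n+1})\theta^{4j}N_k$ for all $j$, and the first four values give $N_k\le1.23\,\theta^k$ for all $k$. The sequences $(27/4)^kb_k$ and $16^kc_k^2$ decrease, and at $k=4$ they are less than $0.323$ and $0.166$. Finally, $\theta^4/108=729$ and $2\cdot1.23^4\cdot0.323\cdot0.166<1/4$.
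\end{proof}

\begin{lemma}\label{asym}
Put $Z=e_1-(e_2+e_3)/2$ and $\eta=(e_2-e_3)/(2Z)$, and suppose that $0<|\eta|<10^{-3}$. Write
$$
U_k=(-1)^kb_kZ^{3k-1}\tilde U_k,\qquad V_k=c_k(e_2-e_3)^{2k}Z^k\tilde V_k .
$$
For $k\ge1$, both $\log|\tilde U_k|$ and $\log|\tilde V_k|$ have absolute value at most $27k|\eta|^2$.
\end{lemma}
\begin{proof}
Let $J_k$ be the integral of $C^k$ between two roots of $C$. The derivatives of $C^{k+1}$, $tC^{k+1}$ and $t^2C^{k+1}$ have integral zero. Eliminating the integrals of $tC^k$ and $t^2C^k$ from these relations gives
$$
3(3k+5)(3k+7)J_{k+2}=(k+2)\bigl((2k+3)TJ_{k+1}+(k+1)\Delta J_k\bigr).
$$
Both $U_k$ and $V_k$ satisfy this recurrence. After an affine change of variable, $C=(t-1)(t^2-\eta^2)$, so that $T=-2(1-9\eta^2)$ and $\Delta=4\eta^2(1-\eta^2)^2$. With
$$
\kappa_k=\frac{3(3k+2)(3k+4)}{(2k+1)(2k+3)},
$$
which decreases from $\kappa_0=8$, $\kappa_1=7$ to $27/4$, we obtain
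\begin{align*}
\tilde U_{k+2}&=(1-9\eta^2)\tilde U_{k+1}+\kappa_k\eta^2(1-\eta^2)^2\tilde U_k,&&\tilde U_0=0,\quad\tilde U_1=1+3\eta^2,\\
(1-\eta^2)^2\tilde V_k&=(1-9\eta^2)\tilde V_{k+1}+\kappa_{k+1}\eta^2\tilde V_{k+2},&&\tilde V_0=\tilde V_1=1 .
\end{align*}
By induction, $|\tilde U_{k+1}/\tilde U_k-1|\le18|\eta|^2$ for $k\ge1$.

The number $\tilde V_k$ is a weighted mean of $(1-\eta t)^k$ over $[-1,1]$, so $|\tilde V_k|\le(1+|\eta|)^k$. If $|\tilde V_{k+1}|>2|\tilde V_k|$ for some $k$, the recurrence gives the same inequality for all larger $k$, contradicting this bound. Hence $|\tilde V_{k+1}|\le2|\tilde V_k|$ always. The recurrence now shows that no $\tilde V_k$ vanishes and that $|\tilde V_k/\tilde V_{k+1}-1|\le26|\eta|^2$.
\end{proof}

Suppose now that two solutions $P$ and $Q$ satisfy the inequality of Proposition \ref{P1}, with $X=X_\alpha(P)<X_\alpha(Q)$. We work at $P$ and write $Q=(x,y)$, so that $y\geq 1$ and $|x-\alpha y|<1$. Since $M^6\ge|D|\ge275$,
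$$
\delta\le 2/(109M^6)<7\cdot10^{-5}.
$$
For a root $z$ of $f$, let $\Theta_k(z)$ be the value of $\Theta_k$ for $C=f(t)/(t-z)$. By symmetry it is a polynomial in $z$ with rational coefficients. By Lemma \ref{denom}, the four numbers $N_k\Theta_k(z)$ are the conjugates of an algebraic integer of $\mathbb{Q}(\alpha)$.

For $z=\beta_j$ take $e_1=\alpha$. Then $|Z^2(1-\eta^2)|=X^3/X_j$, and $|\eta|\le0.51\delta$ by Lemma \ref{cluster}. Lemma \ref{asym} gives
\begin{equation}\label{sizes}
|U_k|=b_k\Bigl(\frac{X^3}{X_j}\Bigr)^{(3k-1)/2}e^{\epsilon},\qquad
|V_k|=c_k\Bigl(\frac{M_j}{X_j}\Bigr)^{2k}\Bigl(\frac{X^3}{X_j}\Bigr)^{k/2}e^{\epsilon'},
\end{equation}
with $|\epsilon|,|\epsilon'|\le8k\delta^2$.

\begin{lemma}\label{nonzero}
For $k\ge1$, none of the numbers $\Theta_k(z)$ is zero.
\end{lemma}
\begin{proof}
If one vanishes, then all do, and $|V_k/U_k|=|x-\alpha y|/y$ is the same for $j=1,2,3$. By \eqref{sizes},
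\begin{equation}\label{compare}
\left|\log\frac{M_i}{M_j}-\frac{2k+1}{4k}\log\frac{X_i}{X_j}\right|\le16\delta^2 .
\end{equation}
With Lemma \ref{cluster} this gives $|M_i^2-M_j^2|\le4\delta M^2$. Then \eqref{ident2} gives $|I|\le5\delta M^2<1$. Hence $I=0$, and \eqref{ident2} shows that $M_1=M_2=M_3$.

The points $w_j=X/(\alpha-\beta_j)$ now form an equilateral triangle of side $\delta$, whose centre has absolute value at least $0.99$. By \eqref{ident}, $\sum_{i<j}(|w_i|^2-|w_j|^2)^2\ge5\delta^2$. But \eqref{compare} gives $|\log(X_i/X_j)|\le32\delta^2$, so this sum is at most $3(65\delta^2)^2<5\delta^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We have $|x-\beta_jy|\ge yX_j-1\ge yX/2$, so $|x-\alpha y|\le8/X^3$. It follows that $|x-\beta_jy|/(yX_j)$ is within $2\delta^2$ of $1$, and that $|x-\alpha y|\le e^{7\delta^2}(yX)^{-3}$. Put $\vartheta=1.001$. By \eqref{sizes} and Lemma \ref{cluster},
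$$
|\Theta_k(\beta_j)|\le\vartheta^k(\sigma+v_j),\qquad\text{where }\ \sigma=b_kX^{3k-4}y^{-3},\quad v_j=c_kM_j^{2k}X^{-k}y .
$$

For $z=\alpha$ the roots of $C$ have diameter $g$. On the segments joining them $|C|\le\mu g^3$, where $\mu=4/27$ if they are real and $\mu=\sqrt3/8$ in general. To see the latter, let $v\le g^2/4$ be the product of the distances from a point of a segment to its ends. By Stewart's formula for a cevian, $|C|\le v\sqrt{g^2-v}$ at that point. Using \eqref{UV} with $|e_1-e_3|=g$, we obtain
$$
|\Theta_k(\alpha)|\le2\vartheta^k\mu^kM^{3k-1}X^{2-3k}y .
$$

Put $z_k=v_2/\sigma$ and $E=729\mu\vartheta^4M_2^2M^5/X^2$. Since $K\ge729\mu\vartheta^4$, we have $E\le M_2/M\le1$. Also $\prod_j(\sigma+v_j)\le\sigma v_2v_3(1+z_k)^3/z_k^2$. The norm of $N_k\Theta_k(\alpha)$ is a non-zero integer, so Lemma \ref{growth} gives, for every $k\ge1$,
\begin{equation}\label{window}
\frac{z_k^2}{(1+z_k)^3}\le\frac{E^k}{4MX^2}\le\omega,\qquad\text{where }\ \omega=\frac{E}{4MX^2}<10^{-5}.
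\end{equation}

Now $z_1=2y^4M_2^2>1$ and $z_{k+1}/z_k=\kappa_kM_2^2/(4X^4)<1/2$. Choose $k\ge1$ with $z_k\ge1>z_{k+1}$. By \eqref{window}, $z_k\ge0.999/\omega$ and $z_{k+1}^2\le1.03\,\omega$. Therefore
$$
\Bigl(\frac{27M_2^2}{16X^4}\Bigr)^2\le1.04\,\omega^3=\frac{1.04\,E^2}{64M^3X^6}\cdot\frac{729\mu\vartheta^4M_2^2M^5}{X^2}.
$$
This gives $M_2^2\le4.2\,\mu M^2E^2\le0.91M_2^2$, a contradiction.
\end{proof}

\section{An Arithmetic Gap Principle}\label{gap}

In this section and the next we work at a solution $P\in\mathfrak{T}$. Given a real root $\alpha$, let $Q=(p,d)$, with $d\ge1$, be the solution with the second largest value of $X_\alpha$. By \eqref{XQ}, $|p-\alpha d|<1$. Put
$$
\varepsilon=F(p,d),\qquad e=\frac pd-\alpha,\qquad C(t)=\frac{f(t)}{t-\alpha},\qquad
\Lambda=\frac{\sqrt{K'M_2M^6}}{X^3},
$$
where $K'=110$ in signature $(4,0)$ and $K'=161$ in signature $(2,1)$. Note that $|\Delta(C)|=|D|/X^6$.

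\begin{lemma}\label{succ}
If all $X_j\ge2.5$, then $|e|\le0.072/d^4$, and either $d=1$ or $d^2<\Lambda$.
\end{lemma}
\begin{proof}
Start from $|e|<1$ and apply $|e|\le d^{-4}\prod(X_j-|e|)^{-1}$ three times. If $d\ge2$, it follows that $|p-\beta_jd|\ge0.9982\,dX_j$. Then \eqref{XQ} gives $X_\alpha(Q)^2\ge0.992\,X^6d^4$, while $X_\alpha(Q)^2<KM_2M^6$ by Proposition \ref{P1}.
\end{proof}

We attach to $P$ and $Q$ the monic cubic with integer coefficients
$$
G(z)=\frac{F(z,d)-\varepsilon}{z-p},
$$
and write $h=h(G)$ and $\Delta=\Delta(G)$.

\begin{lemma}\label{cong}
If $d\ge2$, then $|\Delta|\ge23$ or $(h,\Delta)=(-2,-16)$.
\end{lemma}
\begin{proof}
Modulo $d^2$ we have $G\equiv z^3+(p+a_1d)(z^2+pz+p^2)$ and
$$
\varepsilon\equiv p^4+a_1p^3d,\qquad h\equiv-2p^2-a_1pd,\qquad\Delta\equiv-16p^6-24a_1p^5d .
$$
Hence
\begin{equation}\label{congs}
h^2\equiv4\varepsilon,\qquad\Delta\equiv8\varepsilon h\pmod{d^2}.
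\end{equation}
Suppose that $|\Delta|<23$. Then $G$ is reducible, so it is a translate of $z(z^2+bz+c)$ with $b,c\in\mathbb{Z}$. We have $h=b^2-3c$ and $\Delta=c^2(b^2-4c)$.

If $\Delta=0$, then \eqref{congs} gives $d^2\mid256$. So $d$ is even and $G\equiv(z+1)^3\pmod 2$. Thus $F(z,d)-\varepsilon$ has four odd integer roots. Their elementary symmetric functions satisfy $4\mid\sigma_2$ and $8\mid\sigma_3$. Odd squares are $1$ modulo $8$, so $\sigma_3\equiv\sigma_1\sigma_4$ and $2\sigma_2\equiv\sigma_1^2-4\pmod8$. These give $8\mid\sigma_1$ and then $\sigma_2\equiv2\pmod4$, a contradiction.

If $c=\pm1$, then $\Delta=h-c$, and \eqref{congs} gives $4\varepsilon(8\varepsilon-1)^2\equiv1\pmod{d^2}$. For $\varepsilon=1$ this says that $d^2\mid195$. For $\varepsilon=-1$ it says that $d^2\mid325$, so $d=5$ and $p^4\equiv-1\pmod5$. Both are impossible.

If $|c|\ge2$ and $\Delta\ne0$, then $c=2$ and $(h,\Delta)$ is $(3,4)$ or $(-2,-16)$. The first pair violates \eqref{congs}.
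\end{proof}

\begin{lemma}\label{perturb}
If all $X_j\ge\max(5,4g)$, then $|e|<0.01$, $|h-d^2h(C)|\le3.06/(dX)^2$, and
$$
|\Delta|\le\Bigl(d^3\sqrt{|\Delta(C)|}+\frac{5.5}{dX}\Bigr)^2+\frac{4.6\,d^2g^3}{X}.
$$
\end{lemma}
\begin{proof}
Put $\rho=p/d$ and $G_0(t)=d^{-3}G(dt)=f[t,\rho]$. Translate by a real number so that $C=t^3+bt+c$. Then
$$
G_0=C+e\,C[t,\rho]=C+e(t^2+\rho t+\rho^2+b).
$$
We have $|b|\le g^2/3$, $|c|\le g^3/\sqrt{27}$, and $|\alpha|\ge\min X_j-2g/3\ge g/0.3$. Hence $X^3=|C(\alpha)|\ge0.9648|\alpha|^3$. As in Lemma \ref{succ}, $|e|\le1.005/(d^4X^3)$, and so $|\rho|\le1.014X$. Therefore
\begin{align*}
|h(G_0)-h(C)|&=|e|\,|e-3\rho|\le3.06/(d^4X^2),\\
|T(G_0)-T(C)|&=|e|\,|27\rho^2+18b-9e\rho+2e^2|\le28.3/(d^4X).
\end{align*}
Also $|h(C)|\le g^2$ and $|T(C)|\le2g^3+\sqrt{27|\Delta(C)|}$. From $27\Delta=d^6(4h(G_0)^3-T(G_0)^2)$ we obtain
$$
|\Delta|\le\Bigl(d^3\sqrt{|\Delta(C)|}+\frac{5.45}{dX}\Bigr)^2+\frac{4.2\,d^2g^3}{X}+\frac{1.4\,d^2g^4}{X^2}+\frac{4.2\,g^2}{d^2X^4}+\frac{4.3}{d^6X^6}.
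$$
The claim follows, since $X\ge\max(5,4g)$.
\end{proof}

\begin{prop}\label{crit}
Suppose that all $X_j\ge5$ and that $g\le1.1$. Suppose also that
$$
\Xi=\Bigl(\Lambda^{3/2}\sqrt{|\Delta(C)|}+\frac{2.75}{X}\Bigr)^2+\frac{4.6\,\Lambda g^3}{X}
$$
is less than $23$ in signature $(4,0)$, or less than $16$ in signature $(2,1)$. Then, after a substitution $t\mapsto\pm t+k$,
$$
f=(t-p)t^3+\varepsilon\qquad\text{or}\qquad f=(t-p)t^2(t-1)+\varepsilon,
$$
with $|p-\alpha|<0.01$. The second case requires $g>0.9$.
\end{prop}
\begin{proof}
If $d\ge2$, then $|\Delta|\le\Xi$ by Lemmas \ref{succ} and \ref{perturb}. In signature $(4,0)$ we also have $h(C)\ge0$, so $h\ne-2$. This contradicts Lemma \ref{cong}. Hence $d=1$ and $f=(t-p)G+\varepsilon$.

Since $|\Delta(C)|\le g^6$, Lemma \ref{perturb} gives $|h|\le g^2+0.13<2$ and $|\Delta|<23$. As $h$ is a square modulo $3$, it is $0$ or $1$, and $h=1$ requires $g>0.9$. We may accordingly take $G=t^3+c$ or $G=t^3-t^2+c$. The discriminants are $-27c^2$ and $4c-27c^2$, so $c=0$.
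\end{proof}

\section{Three Solutions with Pairwise Determinant One}\label{farey}

One configuration needs a different argument.

\begin{prop}\label{tri}
Work at $P\in\mathfrak{T}$ and suppose that $|f(0)|=|f(1)|=1$. Let $f=f_1f_2$, where $f_1$ and $f_2$ are real monic quadratics. Suppose that $f_1$ has real roots, at distance $s$ from each other. Suppose that the roots of $f_2$ have real parts in $(0,1)$ and are at distance $s'$ from each other, with $s'\le1/8$ if they are not real.
\begin{enumerate}
\item We have $f(0)=f(1)$, and $f_1$ has no root in $[0,1]$.
\item Suppose further that $s'\le5/16$, and that $s\ge4.7$ if $f(0)=-1$ and $s\ge3.4$ if $f(0)=1$. Then
$$
f=(t-p)t(t-1)(t-j)+\varepsilon,
$$
where $j,p\in\mathbb{Z}$, $p\ge4$ or $p\le-3$, and $p$ is within $0.1$ of a root of $f_1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha$ be a root of $f_1$ at the greatest distance $E$ from $[0,1]$, and let $\alpha'$ be the other root. In each case below we shall see that $E\ge2.3$ and all $X_j\ge2.5$. We first draw the consequences of this.

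By Lemma \ref{succ}, the integers $|p|$ and $|p-d|$ are $m$ and $m+d$ in some order, where $m>2d$ and $|m/d-E|\le0.072/d^4$. From $F(p,d)=\varepsilon$ we obtain
\begin{equation}\label{div}
p\mid f(0)d^4-\varepsilon,\qquad p-d\mid f(1)d^4-\varepsilon,\qquad m^4\equiv\varepsilon\pmod d .
\end{equation}
If $d=1$, this forces $f(0)=f(1)=\varepsilon$, and $f$ has the form in (2). For $2\le d\le19$, factoring $d^4\pm1$ shows that the pairs $(d,m)$ with $m>2d$ for which each of $m$ and $m+d$ divides one of $d^4\pm1$ are
$$
(2,15),\quad(7,25),\quad(9,32),\quad(13,35),\quad(18,95).
$$
Only the first has $m^4\equiv\pm1\pmod d$, and it requires $f(0)\ne f(1)$.

Now let $d\ge20$. If $f(0)=f(1)$, then $m(m+d)\le d^4+1$, so $m<d^2$ and
\begin{equation}\label{same}
d^4\ge\max(160000,\ 7900E).
\end{equation}
If $f(0)\ne f(1)$, write $d^4\mp1=mm_1$ and $d^4\pm1=(m+d)m_2$. Then $m(m_1-m_2)=dm_2\mp2>0$, so $(m-2)(m+d)\le d^5+d$. Hence $m^2<d^5$ and
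\begin{equation}\label{opp}
d^4>1700E .
\end{equation}

(1) We have $f_1(0)=f(0)/f_2(0)$ and $f_1(1)=f(1)/f_2(1)$, where $f_2(0),f_2(1)>0$ and $\sqrt{f_2(0)}+\sqrt{f_2(1)}\le9/8$. Hence $|f_1(0)|+|f_1(1)|>6.3$, and $f_1$ cannot have both roots in $[0,1]$. Also
\begin{equation}\label{trace}
\alpha+\alpha'=1+f_1(0)-f_1(1).
\end{equation}
Suppose that $f(0)\ne f(1)$. Then $0<\alpha'<1$, and $E>5.3$ by \eqref{trace}. Moreover $g\le1.01$ and $E\le X_j\le E+1.01$. Thus $\Lambda^2\le161M^7/X^6<600E$, and \eqref{opp} excludes $d\ge20$. So $d=2$ and $E>7.4$. Since $\sqrt{|\Delta(C)|}\le1/4$, Lemma \ref{perturb} gives $|\Delta|<9$, contrary to Lemma \ref{cong}.

(2) Let $c$ be the mean of the roots of $f_2$. Replacing $t$ by $1-t$ if necessary, we assume that $c\le1/2$, so that $|f_1(0)|\ge|f_1(1)|$. Put $a=|\alpha-c|$, $b=|\alpha'-c|$ and $\zeta=1-c$. By \eqref{trace} there are two possibilities:
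\begin{align*}
f(0)&=1:&&1<\alpha'<\alpha,\quad a=s+b;\\
f(0)&=-1:&&\alpha<0,\quad\alpha'>1,\quad a=s-b,\quad b\le(s+1)/2 .
\end{align*}
In both, $b>1/2$. Since $f_2(1)\ge\zeta^2-s'^2/4$, we have
$$
(a\mp\zeta)(b-\zeta)\zeta^2\le1.11,
$$
with the upper sign in the first case. If $b>1$, the left side is log-concave in $\zeta$ on $[1/2,1]$, so the inequality also holds at $\zeta=1/2$ or at $\zeta=1$. Solving it gives $b\le1.51$ in the first case and $b\le1.81$ in the second. If $s\ge7$, it gives $b\le1.21$ in both. In particular $a\ge2.89$, $E\ge2.3$ and all $X_j\ge2.5$.

Now $M\le(a+0.16)(b+0.16)$ and $X^3\ge s(a^2-0.025)$, whence
$$
\Lambda^2\le237\,a^3(b+0.16)^7/s^2 .
$$
For $s\le7$ the right side is less than $109000$ in the first case and less than $154000$ in the second. For $s\ge7$ it is less than $3600E$, because $a\le E+1$. By \eqref{same} and Lemma \ref{succ}, $d=1$.
\end{proof}

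The exceptional polynomials will be removed by the following lemma.

\begin{lemma}\label{family}
Let $j,p\in\mathbb{Z}$ with $p\ge4$ or $p\le-3$, and put $\psi(t)=t(1-t)|t-p||t-j|$ for $0\le t\le1$.
\begin{enumerate}
\item If $j\notin\{0,1\}$, then $\psi>1$ on a closed interval of length $0.35$.
\item If $j\in\{0,1\}$, and $p\ge8$ or $p\le-7$, then $\psi>1$ on a closed interval of length $0.2$.
\item Otherwise $\psi<1$ throughout, and at most one reduced fraction $x/y\in(0,1)$ satisfies $\psi(x/y)=1-y^{-4}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\psi$ is log-concave. By the symmetry $t\mapsto1-t$ we may assume that $j\ge2$ or $j=0$. For (1), evaluate at $0.3$ and $0.65$. For (2), evaluate at $0.55$ and $0.75$. In case (3), $|t-p|\le\max(7-t,6+t)$. This gives $\psi\le7/8$ on $[0,1/2]$ and $\psi<255/256$ on $[0,1]$, so only $2/3$ can occur.
\end{proof}

\section{Proof of Proposition \ref{P2} for Forms of Signature $(4,0)$}\label{real}

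Write $A=M_1$, $B=M_2$ and $H=\sqrt{BM}$, so that $M=A+B$ and $\sqrt2A\le H\le M\le\sqrt2H$. From $ABM\ge\sqrt{725}$ we get
\begin{equation}\label{rbounds}
M>4.75,\qquad H>3.36,\qquad M\sqrt A>5.18 .
\end{equation}

\begin{lemma}\label{rcrit}
Let $P$ be a solution, $\alpha$ a root, and $\omega=X_\alpha(P)/M$. If $\omega\ge\max(4/3,\sqrt A)$ or $\omega\ge\max(1,3\sqrt A)$, then $P\notin\mathfrak{T}$.
\end{lemma}
\begin{proof}
Suppose that $P\in\mathfrak{T}$. Lemma \ref{cluster} gives $g\le(1+\delta)/\omega$ and
$$
\Xi\le\Bigl(\frac{34A(1-A/M)}{M^{1/4}\omega^{15/2}}+\frac{2.75}{X}\Bigr)^2+\frac{48.3(1+\delta)^3}{\omega^7\sqrt M}.
$$
Under the first hypothesis, $X>6.3$, $\delta<0.12$ and $g<0.85$. As $(1-A/M)M^{-1/4}\le0.8(5A)^{-1/4}$, we find $\Xi\le(3.25+0.44)^2+4.2<23$. Under the second hypothesis, $X>15.5$, $\delta<0.065$ and $g<1.07$, and we find $\Xi\le(1.91+0.18)^2+14.9<23$. In both cases all $X_j>5$, so Proposition \ref{crit} applies.

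Thus $f'(0)=0$. Since all roots of $f$ are real, $f(0)f''(0)<0$. Hence $f=(t-p)t^2(t-1)+\varepsilon$ with $\varepsilon p<0$, and $g>0.9$. The second hypothesis must therefore hold, with $\omega<1.2$, and so $A<0.16$.

On the other hand, $|p|\ge4$ because $X_j>5$. The function $|f-\varepsilon|$ is log-concave between its zeros, so $f$ has at most two real roots outside $(0,1)$. Thus the roots other than $\alpha$ satisfy $r_1<0<r_2<r_3<1$. Lemma \ref{family} gives $|p|\ge7$ and $r_3-r_2>0.2$, and $\psi(r_2)=1$ gives $r_2>(|p|+1)^{-1/2}$. Therefore
$$
A=X_1g_1\ge(|p|-1.2)\min\bigl(0.2,(|p|+1)^{-1/2}\bigr)>1,
$$
a contradiction.
\end{proof}

Pair the roots so that $A=ss'$, where $s=|\alpha_1-\alpha_2|$ and $s'=|\alpha_3-\alpha_4|$, and let $f=f_1f_2$ be the corresponding factorization. The two pairs do not interlace, since the interlacing pairing gives $M$. The numbers $s$ and $s'$ depend on the solution at which we work. By \eqref{move}, at another solution $R$, given by $\rho=x/y$,
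\begin{equation}\label{smove}
s(R)=s\,y^2|f_2(\rho)|=\frac{s}{y^2|f_1(\rho)|}.
\end{equation}

Suppose that $|\mathfrak{T}|\ge5$. After interchanging the pairs if necessary, three elements of $\mathfrak{T}$ satisfy $s\ge s'$, that is, $s\ge\sqrt A$. We show that this is impossible.

At a solution with $s\ge s'$, make a real translation and a reflection so that
$$
f_1=(t-n)^2-s^2/4,\qquad f_2=t^2-s'^2/4,\qquad n\ge0 .
$$
Call the root $n+s/2$ the \emph{type} of the solution. The other two invariants are $|n^2-(s\pm s')^2/4|$, so one of the following holds:
\begin{align*}
&\text{\emph{separate} position:}&&n^2=M+(s-s')^2/4;\\
&\text{\emph{nested} position:}&&n^2=(s+s')^2/4-M=(s-s')^2/4-B .
\end{align*}
In nested position $s\ge\sqrt M+\sqrt B\ge2\sqrt H$. In both positions the numbers $f_2(n\pm s/2)$ are positive with product $H^2$. We write them as $H\xi^{\pm2}$ with $\xi\ge1$. Their sum is $s^2\pm(M+B)$, so
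\begin{equation}\label{xi}
(\xi+1/\xi)^2\le s^2/H+4.13 .
\end{equation}

\begin{lemma}\label{convert}
If a solution of type $\alpha$ has $s\ge Y+1$, where $Y\ge M$, then $X_\alpha\ge Y$.
\end{lemma}
\begin{proof}
In separate position all $X_j\ge s$. In nested position the least $X_j$ is $z=n+(s-s')/2\ge\sqrt B>1$, and $M=(z+s')(s-z)\ge z(Y+1-z)$. This forces $z\ge Y$.
\end{proof}

\medskip\noindent\textbf{Case 1: all three solutions have $s\ge4/3$.}
Two of them, $S$ and $R$, have the same type, say $\alpha_1$. Order them so that $\xi_S\le\xi_R$, and work at $S$. By \eqref{move}, $\xi_R^2/\xi_S^2=|u_2/u_1|$. So $R$ is given by $\rho=n+v$ with $v\ge0$.

Suppose first that $S$ is in separate position. Then $n\ge\sqrt M$ and
$$
f_2(\rho)=M+s^2/4-A/2+2nv+v^2\ge7M/8>4.15 .
$$
Hence $v^2\ge s^2/4-0.241$, so $v\ge0.338s$. It follows that
$$
f_2(\rho)\ge M\Bigl(1+\frac{0.78}{\sqrt M}\Bigr),\qquad|\rho-\alpha_2|\ge s-\frac2{sM}\ge s\Bigl(1-\frac{0.52}{\sqrt M}\Bigr).
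$$
Thus $|u_2u_3u_4|\ge sM$. Also $|f'(\alpha_1)|=sf_2(\alpha_1)\ge sM$. By \eqref{XQ}, $X_{\alpha_1}(R)\ge sM$, contrary to Lemma \ref{rcrit}.

Suppose next that $S$ is in nested position. We have $s\le|u_1|+|u_2|$ and $|u_1u_2|=s/s(R)$. With \eqref{xi} this gives
$$
s\,s(R)\le(\xi_R/\xi_S+\xi_S/\xi_R)^2\le s(R)^2/H+4.13 .
$$
Since $s\ge2\sqrt H$, this quadratic inequality fails at $s(R)=4/3$. So $s(R)$ is at least the larger root, and
$$
s(R)\ge Hs-4/3\ge M\sqrt{2H}-4/3\ge M\sqrt H+1 .
$$
By Lemma \ref{convert}, $X_{\alpha_1}(R)\ge M\sqrt H$, again contrary to Lemma \ref{rcrit}.

\medskip
From now on we work at the solution $S$ with the least $s$ among the three, and $s<4/3$. Then $S$ is in separate position. Write the other two solutions $R_i$ as $\rho_i=x_i/y_i=n+v_i$, with $y_1\le y_2$. We have
\begin{equation}\label{vi}
v_i^2\le\frac{s^2}4+\frac1{y_i^4|f_2(\rho_i)|}\le\frac{s^2}4+\frac1{y_i^2},
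\end{equation}
the second inequality by \eqref{smove}. So $|v_i|\le1.202$, whence $\rho_i>s'/2$ and $f_2(\rho_i)>0$. We shall use $sM>5.18$ and the implication
\begin{equation}\label{f2}
\max(|v_i|,s/2)\le V\le\sqrt M\quad\Longrightarrow\quad f_2(\rho_i)\ge M-2V\sqrt M .
\end{equation}

\medskip\noindent\textbf{Case 2: $s\le1/3$.}
Here $M>15.54$. Applying \eqref{vi} and \eqref{f2} alternately gives $|v_i|\le1.014$, then $|v_i|\le0.402$, and then $|v_i|\le0.331$. Hence $sf_2(\rho_i)\ge4.3$. Also $|\rho_1-\rho_2|<1$, so $y_2\ge2$. One more application gives $f_2(\rho_2)\ge M(1-0.275s)$.

By Lemmas \ref{rcrit} and \ref{convert}, $s(R_2)<M+1$. Thus $w=y_2^2s$ satisfies
$$
w<\frac{1+s/5.18}{1-0.275s}\le1+0.52s,\qquad\text{so }\ w<1.18\ \text{ and }\ w<1+\frac{0.62}{y_2^2}.
$$
Put $\lambda=y_2/y_1$ and $k=|x_1y_2-x_2y_1|\ge1$. By \eqref{vi},
$$
k\le y_1y_2(|v_1|+|v_2|)\le\sqrt{\frac{w^2}{4\lambda^2}+\frac{w}{4.3y_1^2}}+\frac1\lambda\sqrt{\frac{w^2}4+\frac{w}{4.3y_2^2}} .
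$$
The right side is less than $0.93$ if $y_1=1$, and less than $0.89$ if $y_1\ge2$ and $\lambda\ge3/2$. If $\lambda=1$, it is less than $2$, whereas $y_2$ divides $k$. If $1<\lambda<3/2$, then $y_2\ge4$, and $|v_i|\le s/2+1/(4.3y_i^4)$ gives
$$
k\le\frac1\lambda\Bigl(w+\frac{\lambda^4+1}{4.3y_2^2}\Bigr)\le\Bigl(1-\frac1{y_2}\Bigr)\Bigl(1+\frac{2.1}{y_2^2}\Bigr)<1 .
$$
Each alternative is contradictory.

\medskip\noindent\textbf{Case 3: $1/3<s<4/3$ and $y_2\ge2$.}
By \eqref{vi}, $|v_2|\le5/6$, so $sf_2(\rho_2)\ge1.21$ by \eqref{f2}. Then \eqref{vi} gives $2|v_2|\le s+0.104$, and
$$
\frac{s(R_2)-1}M\ge4s\Bigl(1-\frac{s+0.104}{\sqrt M}\Bigr)-\frac1M .
$$
For $s\le1$, use $1/M\le s/5.18$ to bound the right side below by the concave function $s\bigl(3.8-1.76(s+0.104)\sqrt s\bigr)$. This exceeds $3s$ for $s\le4/9$, and it exceeds $4/3$ at $s=4/9$ and $s=1$. For $1\le s\le4/3$, use $M>4.75$ and concavity to bound the right side below by $1.6$. Thus $s(R_2)\ge M\min(3s,4/3)+1$, contrary to Lemmas \ref{rcrit} and \ref{convert}.

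\medskip\noindent\textbf{Case 4: $1/3<s<4/3$ and $y_1=y_2=1$.}
Say $\rho_1<\rho_2$. If $\rho_2-\rho_1\ge2$, then $v_2\ge0.798$ and $f_2(\rho_2)>8$, which contradicts \eqref{vi}. So $\rho_2=\rho_1+1$.

We now work at $P=R_2$, by means of the map $t\mapsto1/(\rho_2-t)$, and let $s$ and $s'$ refer to $P$. The solutions $S$ and $R_1$ become $0$ and $1$, and the roots of $f_2$ lie in $(0,1)$. By Proposition \ref{tri}(1), $f_1$ has no root in $[0,1]$. Put $N=\max(|f_1(0)|,|f_1(1)|)$. Since $\sqrt{f_2(0)}+\sqrt{f_2(1)}\le1$, we have $N\ge4$. After the reflection used in the proof of Proposition \ref{tri}(2), $N=|\alpha|\alpha'$ with $|\alpha|>1$ and $\alpha'>1$. Hence $s\le N+1$. Both $S$ and $R_1$ satisfy $s\ge s'$, so \eqref{smove} gives
\begin{equation}\label{sprime}
s'\le\frac s{N^2}\le\frac{N+1}{N^2}\le\frac5{16}.
\end{equation}
On $[0,1]$ we have $|f_1|\le N+1/4$. Therefore
$$
\sqrt{725}\le ss'|f_1(\alpha_3)f_1(\alpha_4)|\le(17s/16)^2,
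$$
and $s>4.8$. So Proposition \ref{tri}(2) applies.

As $f$ has two roots in $(0,1)$, we have $f=\varepsilon(1-\psi)$ on that interval, and $\psi>1$ only between those roots. This excludes case (3) of Lemma \ref{family}, and \eqref{sprime} excludes case (1). In case (2) we have $N>6.9$, so \eqref{sprime} gives $s'<0.2$, a contradiction. This proves Proposition \ref{P2} in signature $(4,0)$.

\section{Proof of Proposition \ref{P2} for Forms of Signature $(2,1)$}\label{mixed}

Suppose that $|\mathfrak{T}|\ge5$, and let $\beta$ be a non-real root. Choose $P\in\mathfrak{T}$ at which $|x-\beta y|$ is largest, and work at $P$. Let $c=\operatorname{Re}\beta$ and $\tau=|\operatorname{Im}\beta|$. Name the real roots $\alpha,\alpha'$ so that $a=|\alpha-\beta|\ge b=|\alpha'-\beta|$. Put $s=|\alpha-\alpha'|$ and $H=ab$.

Then $|s-a|\le b$, $X^3=a^2s$, $g=\max(b,2\tau)$ and $\sqrt{|\Delta(C)|}=2\tau b^2$. The invariants $M_j$ are $H$, $H$ and $2\tau s$. Hence, with \eqref{disc},
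\begin{equation}\label{cd}
\tau sH^2\ge8.29,\qquad\Lambda^2\le161\,abg^6\max\bigl((a/s)^2,(s/a)^4\bigr).
\end{equation}

Take four other elements $\rho_i=x_i/y_i$ of $\mathfrak{T}$, with $y_1\le\dots\le y_4=y$, and put $\zeta_i=|\rho_i-\beta|$. Then
\begin{equation}\label{zeta}
\tau\le\zeta_i\le1/y_i,\qquad y_i^4\zeta_i^2\,|\rho_i-\alpha|\,|\rho_i-\alpha'|=1 .
\end{equation}
In particular $|x_i-cy_i|<1$. So at most two of the $y_i$ equal $1$ and at most one equals $2$. Thus $y_3\ge2$ and $y\ge3$.

The first polynomial of Proposition \ref{crit} cannot occur here. Indeed, for $f=(t-p)t^3+\varepsilon$ with all $X_j\ge5$, we have $|\alpha'|,|\beta|<0.6$ and $|\rho_4|<1$. Since $|f|<1$ at $\alpha'$ and at $\rho_4$, both have the sign of $\varepsilon p$. The equation $f'(0)=0$ says that
\begin{equation}\label{recip}
2c/|\beta|^2=-1/\alpha'-1/\alpha,
\end{equation}
so $c$ has the opposite sign. Then $\zeta_4>|\rho_4|\ge1/y$, contrary to \eqref{zeta}.

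\medskip\noindent\textbf{Case 1: $b\le2/3$.}
Here $g\le2/3$, and \eqref{cd} gives $a>3.6$. The third divided difference of $C$ equals $1$, and $|C(\rho_i)|\le y_i^{-4}/(a-1)$. Therefore
$$
a-1\le\sum_iy_i^{-4}\prod_{j\ne i}|\rho_i-\rho_j|^{-1}\le y_1y_2y_3y_4\sum_iy_i^{-2}\le y^3+3y,
$$
where the last step uses convexity in each $y_i\in[1,y]$. If $y=3$, then after an integer translation the $\rho_i$ are four of $0,\frac13,\frac12,\frac23,1$, and the first sum is at most $14.5$. So in all cases
\begin{equation}\label{ay}
a\le16(y/3)^6 .
\end{equation}
By \eqref{zeta}, $(b-\zeta_4)\zeta_4^2\le\gamma/y^3$, where $\gamma=1/(y(a-1/3))<0.103$.

Suppose that $b\le2\zeta_4$, and put $\kappa=y\zeta_4\le1$. Then $by\le\min(2\kappa,\kappa+\gamma/\kappa^2)\le1+\gamma$. Now \eqref{cd} gives $a>5.5$, and hence $b\le1.07/y$ and $g\le2/y$. Consequently
$$
\Lambda^2\le14300\,a/y^7,\qquad 2\tau b^2\le2.3/y^3 .
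$$
Suppose instead that $b>2\zeta_4$. Then $g=b$ and $\tau^2\le2/(y^4(a-1/3)b)$. Now \eqref{cd} gives $a>5.8$, and consequently
$$
\Lambda^2\le250\,ab^7,\qquad\tau^2\le2.13/(y^4ab).
$$
In both situations all $X_j>5$, and with \eqref{ay} we find
$$
\Lambda^{3/2}\cdot2\tau b^2<2.8,\qquad4.6\,\Lambda g^3/X<2.3 .
$$
So $\Xi<(2.8+0.55)^2+2.3<16$. Since $g<0.9$, Proposition \ref{crit} yields the polynomial that we have just excluded.

\medskip
From now on $b>2/3$. Then $s\le1.5H+2/3$, and for $\zeta\le2/3$,
$$
(a-\zeta)(b-\zeta)\ge(1.5H-\zeta)(2/3-\zeta).
$$
Since $\zeta_4<b/2$, \eqref{zeta} gives $\zeta_4\le2/(9\sqrt H)$, and then \eqref{cd} gives $H>3.4$. It follows that $(a-\zeta_4)(b-\zeta_4)\ge0.79H$, and repeating the argument gives $H>4.35$.

The log-concave function $\zeta^2(1.5H-\zeta)(2/3-\zeta)$ now exceeds $1/16$ at $\zeta=0.14$ and at $\zeta=1/2$. So $\zeta_i<0.14$ whenever $y_i\ge2$. For every $i$ with $\zeta_i<0.14$ we have
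\begin{equation}\label{near}
\zeta_i\le\frac1{y_i^2\sqrt{0.77H}}<\frac{0.55}{y_i^2}.
\end{equation}
In particular $\tau<1/16$, and by \eqref{cd},
\begin{equation}\label{sH}
sH^{3/2}\ge7.27\,y^2 .
\end{equation}

\medskip\noindent\textbf{Case 2: $b>2/3$ and $y_2\ge2$.}
By \eqref{near}, $\rho_2,\rho_3,\rho_4$ lie in an interval of length $0.2$. Three distinct fractions with denominators in $\{2,3,4\}$ span at least $1/4$. So $y\ge5$, and \eqref{sH} gives $H>6.6$. Hence $s\le1.602H$.

If $i<j$ both satisfy \eqref{near}, then $1/(y_iy_j)\le\zeta_i+\zeta_j$. So $\lambda=y_j/y_i$ satisfies $\lambda+1/\lambda\ge\sqrt{0.77H}$, and therefore
$$
\lambda^2\ge L,\qquad\text{where }\ L=0.77H-2.4 .
$$
Thus $y\ge2L$, and \eqref{sH} gives $H^{5/4}\ge4.26L$. This fails at $H=6.6$ and at $H=90$, and by convexity it fails between them. Hence $H>90$, $L\ge0.74H$, and $s>150$ by \eqref{sH}.

If $b\ge1.05$, then $\zeta^2(a-\zeta)(b-\zeta)>1$ at $\zeta=0.14$ and at $\zeta=1$. So \eqref{near} also holds for $i=1$, and $y\ge L^{3/2}$. Then \eqref{sH} gives $1.602H^{5/2}\ge2.9H^3$, which is absurd.

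Hence $g=b<1.05$, $a>148$ and $\Lambda^2\le234a$. Using $\tau\le1/(4L^2\sqrt{0.77H})$ and $a\le1.5H$, we obtain $\Xi<0.1^2+7$. By Proposition \ref{crit}, $f=(t-p)t^2(t-1)+\varepsilon$. The roots other than $\alpha$ satisfy $|t^2(t-1)|<1/140$, so each is within $0.1$ of $0$ or $1$. As $f$ changes sign on $[0.9,1.1]$, the root $\alpha'$ lies there, and so $|\beta|<0.1$. By \eqref{recip}, $|c|\le0.06|\beta|$. Therefore $\zeta_4\ge0.99|\rho_4|\ge0.99/y$, contrary to \eqref{near}.

\medskip\noindent\textbf{Case 3: $b>2/3$ and $y_1=y_2=1$.}
We may assume that $\{\rho_1,\rho_2\}=\{0,1\}$ and $0<c\le1/2$. Then $\rho_3,\rho_4\in(0,1)$, because $|x_i-cy_i|<1$. Proposition \ref{tri}(1) applies with $f_1=(t-\alpha)(t-\alpha')$ and $s'=2\tau<1/8$. By \eqref{sH}, $sH^{3/2}>65$.

If $f(0)=-1$, then $c$ lies between $\alpha$ and $\alpha'$. So $H\le s^2/4+\tau^2$, and hence $s>4.7$.

If $f(0)=1$, then $\alpha,\alpha'>1$ by \eqref{trace}. Put $\zeta=1-c$. Since $f_1(1)\le\zeta^{-2}$,
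$$
f_1(c)=f_1(1)+\zeta\sqrt{s^2+4f_1(1)}+\zeta^2\le\zeta^{-2}+\sqrt{s^2\zeta^2+4}+\zeta^2 .
$$
The right side is convex in $\zeta\in[1/2,1]$. If $s\le3.4$, it is at most $6.88$, and then $H\le(1+4\tau^2)f_1(c)<7$ and $sH^{3/2}<65$. Hence $s>3.4$.

So Proposition \ref{tri}(2) applies. Since $|f(\rho_4)|<1$ and $f$ has no root in $[0,1]$, we have $f=\varepsilon(1-\psi)$ with $\psi<1$ on that interval. We are therefore in case (3) of Lemma \ref{family}. But $\psi(\rho_i)=1-y_i^{-4}$ for both $i=3$ and $i=4$, a contradiction. This completes the proof of Proposition \ref{P2}, and with it the proof of Theorem \ref{main}.

\end{document}
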